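# Asymptotically optimal degree conditions for rainbow paths, cycles and trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge-coloured graph of minimum colour degree $d$ has a rainbow path of length $(1-o(1))d$. This confirms a conjecture of Chen and Li asymptotically. We deduce that, when $d\ge (n+1)/2$, there are rainbow cycles of all lengths up to $(1-o(1))d$. For proper colourings we show that average degree $(1+o(1))k$ forces a rainbow copy of every $k$-edge tree of maximum degree at most $k^{1/7}$. In particular, we determine the rainbow Turán number of paths asymptotically.

## 1. Introduction

Graphs are finite and simple, lengths count edges, and $c(xy)$ is the colour of $xy$. A subgraph is *rainbow* if its edges have distinct colours. The minimum colour degree $\delta^c(G)$ is the least number of distinct colours at a vertex.

Czygrinow, Molla, Nagle and Oursler [7] proved that an $n$-vertex graph with $\delta^c\ge(n+1)/2$ has a rainbow $C_\ell$ for all $3\le \ell\le n/432$. The true range depends on a more basic question: how long a rainbow path does a degree condition force? Greedy arguments lose a factor of two, because every step uses up both a vertex and a colour. We show that this loss is not real.

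### Minimum colour degree

Chen and Li [4, 5] conjectured that $\delta^c(G)\ge d$ forces a rainbow path of length $d-1$. The best general bound was their $\lceil 2d/3\rceil+1$, for $d\ge 8$.

Asymptotically sharp bounds were known in special cases, including properly coloured complete graphs [1], where an exact result is now available [2]. Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [3] treated properly coloured graphs that are regular or have linear minimum degree. Wilson [15] treated properly coloured regular digraphs. We need no assumption on the graph or the colouring.

**Theorem 1.** For every $\varepsilon>0$ and all sufficiently large $d$, every edge-coloured graph with $\delta^c\ge d$ has a rainbow path of length at least $(1-\varepsilon)d$.

This lets us replace the constant $432$ of [7] by the optimal $2+o(1)$.

**Theorem 2.** For every $\varepsilon>0$ and all sufficiently large $n$, every $n$-vertex edge-coloured graph with $\delta^c=d\ge(n+1)/2$ has a rainbow $C_\ell$ for every $3\le \ell\le(1-\varepsilon)d$.

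Both theorems are asymptotically sharp, since a $d$-regular graph can be properly coloured with $d+1$ colours.

### Average degree

Keevash, Mubayi, Sudakov and Verstraëte [11] defined $\mathrm{ex}^*(n,T)$ as the largest number of edges in a properly coloured $n$-vertex graph with no rainbow $T$. For the $k$-edge path $P_k$, Johnston and Rombach [10] proved $\mathrm{ex}^*(n,P_k)\ge kn/2-O_k(1)$, which is conjectured to be tight (see [9]). The best upper bound was $(9k/7+O(1))n$, due to Ergemlidze, Győri and Methuku [8].

**Theorem 3.** Every properly coloured graph of average degree $d$ has a rainbow path of length $d-O(\sqrt d\log^{3/2}d)$. Hence
$$\mathrm{ex}^*(n,P_k)\le \big(k/2+O(\sqrt k\log^{3/2}k)\big)n.$$
Properly coloured $d$-regular digraphs have rainbow directed paths of the same length.

In a properly coloured digraph, arcs sharing a tail or sharing a head have distinct colours. The error term in Theorem 3 improves the $o(d)$ of [3, 15].

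For general $k$-edge trees, greedy embedding needs average degree about $4k$. Montgomery, Pokrovskiy and Sudakov [12] obtained the asymptotically optimal bound for complete host graphs. Crawford, Sankar, Schildkraut and Spiro [6] asked whether minimum degree $k+O(1)$ always suffices.

**Theorem 4.** For sufficiently large $k$, every properly coloured graph of average degree at least $k+k^{0.995}$ contains a rainbow copy of every $k$-edge tree of maximum degree at most $k^{1/7}$.

Disjoint copies of $K_k$ show that this is asymptotically sharp. We do not prove the exact conjectures, nor Theorem 4 for trees of larger maximum degree.

Theorem 1 uses Pósa's rotations [13]. Theorems 3 and 4 build on the recent proof of the Erdős–Sós conjecture found by GPT-6 Astra (see [14, 16]). We take from it the operations of moving a root and gluing at a root. The main new tool there is Lemma 5, which pays for a vertex and a colour at the price of one element.

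## 2. Proof of Theorem 1

Fix $0<\varepsilon<1$ and let $d$ be large. Implicit constants may depend on $\varepsilon$. Suppose that a longest rainbow path $P_0$ has length $\ell\le(1-\varepsilon)d$. Put $U=V(P_0)$ and
$$\lambda=40/\varepsilon,\qquad \beta=\varepsilon^3/54,\qquad \gamma=\beta/(200\lambda).$$

We first reduce the number of colours. Map each colour absent from $P_0$ independently and uniformly to one of $\lceil 2d/\varepsilon\rceil$ new colours. A set of $d$ colours loses at most $\varepsilon d/4$ members in expectation. By the bounded differences inequality, some outcome leaves at least $\ell+\varepsilon d/2$ colours at every vertex of $U$. Fix this colouring. It has at most $3d/\varepsilon$ colours, and $P_0$ is still a longest rainbow path.

### 2.1 An extremal family of paths

A *state* is a rainbow path with vertex set $U$, with a chosen direction. If a state ends at $x$ and $c(xy)$ is absent from it, then $y\in U$ by maximality.

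Let a state end at $x$, and let $y\in U$ be a neighbour of $x$ whose successor $y^+$ is not $x$. The *rotation along $xy$* adds $xy$ and deletes $yy^+$. It reverses the part of the path after $y$, and the new path ends at $y^+$.

A *constraint* is either a colour, required to be absent, or an edge, required to be present. Let $P$ be a state satisfying a set $Q$ of constraints. Define $\mathcal K(P,Q)$ by starting with $\{P\}$ and repeatedly adding any rotation of a member such that

- the rotation is rainbow and satisfies $Q$, and
- the colour of its new edge is absent from some member already present.

For such a family, let $S$ be the set of last vertices of members. Let $Z$ be the set of *frozen* edges, meaning those that lie in every member.

**(A)** *A colour that does not appear on $Z$ is absent from some member.*

Indeed, if a colour appears on every member, no rotation in the construction adds an edge of that colour. The edge of $P$ with that colour is therefore frozen.

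Choose $(P,Q)$ minimising $|S|-|Z|+\lambda|Q|$, and reserve the symbols $\mathcal K,S,Z,Q$ for this choice. Comparison with $(P_0,\varnothing)$ gives $|Q|\le 2d/\lambda=\varepsilon d/20$.

If $P'\in\mathcal K$ satisfies $Q'\supseteq Q$, then $\mathcal K(P',Q')\subseteq\mathcal K$. Minimality gives the following.

**(B)** *The sets $S',Z'$ of $\mathcal K(P',Q')$ satisfy $|S\setminus S'|+|Z'\setminus Z|\le\lambda|Q'\setminus Q|$.*

The last vertex of $P$ has at least $\varepsilon d/2$ edges with distinct colours absent from $P$. They give rainbow rotations with distinct last vertices, and each constraint excludes at most one of them. Hence $|S|\ge\varepsilon d/3$.

For each $x\in S$, take at least $\ell+\varepsilon d/2$ distinctly coloured edges $xy$. Discard

- those whose colour appears on $Z$ (at most $|Z|$);
- those for which $y\in U$ meets no frozen edge (at most $\ell+1-|Z|$);
- those whose colour is in $Q$, or for which $y$ meets an edge of $Q$ (at most $2|Q|$).

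Call the remaining ordered pairs $(x,y)$ *useful*. There are at least $\varepsilon d/3$ for each $x\in S$.

By (A), a rainbow rotation of a member of $\mathcal K$ along a useful pair belongs to $\mathcal K$. It therefore cannot delete a frozen edge. This gives the property that we will contradict.

**(C)** *Suppose $P'\in\mathcal K$ ends at $x$, the pair $(x,y)$ is useful, and $c(xy)$ is absent from $P'$. Then $y\in U$, the edge of $P'$ entering $y$ is frozen, and the edge leaving $y$ is not.*

### 2.2 Freeing many colours

There are at least $\varepsilon^2d^2/9$ useful pairs, and each colour occurs on at most $d$ of them. So at least $\varepsilon^2d/18$ colours are *popular*, meaning that they occur on at least $\beta d$ useful pairs.

Add $t=\lfloor\gamma d\rfloor$ popular colours to the constraints, one at a time. By (B), at most $\lambda t$ popular colours appear on frozen edges of the current family. By (A), we can therefore pass to a member that misses a new popular colour. We obtain a set $B$ of $t$ popular colours and a state $P_1\in\mathcal K$ using none of them.

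Call $y$ a *target* of $x$ if $(x,y)$ is useful and $c(xy)\in B$. Each $x$ has at most $t$ targets, and there are at least $\beta dt$ in total. Thus at least $\beta d/2$ vertices have at least $\beta t/2$ targets.

Let $S_0$ consist of those among them that are last vertices in $\mathcal K(P_1,Q\cup B)$. By (B), $|S_0|\ge\beta d/3$. All their targets lie in $U$.

Split $P_1$ into at most $\sqrt d$ vertex-disjoint subpaths, each with at most $\lceil\sqrt d\rceil$ vertices. For each $x\in S_0$, there are $\Omega(\sqrt d)$ subpaths containing $\Omega(\sqrt d)$ targets of $x$. Select each subpath independently with probability $\gamma/2$, and call the selected ones *windows*. By Chernoff's inequality, we may assume that the windows contain at most $\gamma d$ edges, and that each $x\in S_0$ has $\Omega(\sqrt d)$ windows containing $\Omega(\sqrt d)$ of its targets.

Let $\Pi$ be the set of unordered pairs of distinct vertices in a common window, so $|\Pi|=\Theta(d^{3/2})$. *Join* $x\in S_0$ to $\tau\in\Pi$ if both vertices of $\tau$ are targets of $x$. Every $x$ is joined to at least $\kappa|\Pi|$ pairs, for some $\kappa=\kappa(\varepsilon)>0$.

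### 2.3 Junctions

Call a sequence of elements $(x_i,\tau_i)\in S_0\times\Pi$ *generic* if both of the following hold.

1. The $x_i$ are distinct, and the $\tau_i$ lie in distinct windows that contain no $x_j$.
2. Whenever $y\ne z$ lie in $\bigcup_h\tau_h$ and the pairs $(x_i,y),(x_j,z)$ are useful, $c(x_iy)\ne c(x_jz)$.

A uniformly random sequence of bounded length is generic with probability $1-o(1)$. For condition 2, note that $x_i,x_j,y$ determine at most one offending $z$.

We now run a process with a current state $P'\in\mathcal K$ and current constraints $Q'\supseteq Q$. Initially $P'=P_1$, and $Q'$ consists of $Q$, $B$ and all window edges. We will always have $|Q'\setminus Q|\le2\gamma d$.

Call $x\in S_0$ *available* if it is a last vertex in $\mathcal K(P',Q')$. By (B), at least nine tenths of $S_0$ is available at all times.

Suppose $x$ is available and joined to $\tau$, and that appending $(x,\tau)$ to the earlier choices keeps the sequence generic. We *make the junction* $(x,\tau)$ as follows.

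Take a member of $\mathcal K(P',Q')$ ending at $x$, and write $\tau=\{y',y\}$ with $y'$ before $y$. The only colours of $B$ that can appear on it are those of earlier junction edges. So, by genericity, $c(xy')$ and $c(xy)$ are absent. Rotate along $xy$ to get the new current state. Remove the colour $c(xy)$ from $Q'$, remove $yy^+$ if it is there, and add the edge $xy$.

From now on, all edges of the subpath
$$J=y'\cdots y\,x$$
remain constraints, since genericity keeps later junctions from deleting them. By (C), $y'$ meets a frozen edge outside $J$.

Say that $x\in S_0$ *wins* if there are two junctions $(x_1,\tau_1)$ and $(x_2,\tau_2)$ such that each of $x,x_1,x_2$ is joined to both $\tau_1$ and $\tau_2$. We create winners in two phases. Densities are relative to $S_0$, $\Pi$ and their products.

**Phase 1.** Put $\kappa_1=(\kappa/10)^4/2$. A junction $(x_1,\tau_1)$ *covers* $x$ if $x$ is joined to $\tau_1$ and at least $\kappa_1|\Pi|$ pairs are joined to both $x$ and $x_1$.

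While less than $4/5$ of $S_0$ is covered, the set $X$ of available uncovered vertices has density at least $1/10$. By two applications of Cauchy–Schwarz, the fully joined quadruples $(x_1,x,\tau_1,\tau)\in X^2\times\Pi^2$ have density at least $2\kappa_1$. Those in which $x,x_1$ share fewer than $\kappa_1|\Pi|$ pairs have density at most $\kappa_1$.

Hence the possible junctions that would cover at least $\kappa_1|S_0|/2$ new vertices have density at least $\kappa_1/2$. Make a uniformly random one of them. This phase takes at most $2/\kappa_1$ steps.

**Phase 2.** While less than half of $S_0$ wins, the covered, available, non-winning vertices have density at least $1/5$. Some Phase 1 junction $(x_1,\tau_1)$ covers a set $X'$ of them with density at least $\kappa_1/10$.

Consider the pairs $(x_2,\tau_2)$ with $x_2\in X'$ and $\tau_2$ joined to both $x_1$ and $x_2$. They have density at least $\kappa_2=\kappa_1^2/10$. Those for which $\tau_2$ is joined to at least $\kappa_2|S_0|/2$ vertices of $X'$ have density at least $\kappa_2/2$. Make a uniformly random such junction. All vertices of $X'$ joined to $\tau_2$ now win, so this phase takes at most $2/\kappa_2$ steps.

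Finally, choose a uniformly random available winner $x$, together with a uniformly random element of $\Pi$.

We abort the process if genericity fails. There are boundedly many choices, and each is uniform on a set of density bounded below. So the law of the sequence, padded with uniform choices to a fixed length, is at most a constant times the uniform law. The probability of aborting is therefore $o(1)$. Fix a successful outcome.

### 2.4 The contradiction

Take a member of the current family ending at $x$. Let $J_i=y_i'\cdots y_ix_i$, for $i=1,2$, be the two disjoint subpaths that witness that $x$ wins.

By genericity, $c(xy_i')$ is absent. By (C), the frozen edge at $y'_i$ enters $y'_i$, so both $J_i$ are traversed from $y_i'$ to $x_i$. By symmetry, assume that $J_1$ comes first.

Rotate along $xy_1$. This deletes $y_1x_1$. By genericity, no other edge of the path has colour $c(xy_1)$. So the result is rainbow and belongs to $\mathcal K$. It ends at $x_1$, and $J_2$ has been reversed, so the edge *leaving* $y_2'$ is frozen.

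But $(x_1,y_2')$ is useful, and its colour is absent by genericity. This contradicts (C). ∎

## 3. Proof of Theorem 2

By the theorem of [7] quoted in the introduction, we may assume $\ell>n/432$. Suppose there is a sequence of counterexamples with $n\to\infty$. We pass to subsequences freely.

At each vertex choose $d$ distinctly coloured edges as its *out-arcs*. An edge may be an arc in both directions. Let $\mu_j^a$ be the distribution after $j$ steps of the random walk along arcs from $a$.

We use a standard reservoir argument. Let $L$ be constant. Suppose each relevant pair of vertices is linked by $\Omega(n^{L-1})$ rainbow paths of length $L$, called *connectors*, and that any given internal vertex or colour lies in $O(n^{L-2})$ of them. Then each pair has $\Omega(n)$ connectors that are disjoint in internal vertices and colours.

Reserve each vertex and colour independently with probability $\varepsilon/20$. With high probability, each pair has $\Omega(n)$ disjoint reserved connectors, and each vertex loses at most $\varepsilon d/5$ out-arcs to the reservoir. In each case below, Theorem 1 then gives an unreserved rainbow path of length greater than $\ell$ in the relevant subgraph.

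**Case 1: for some constant $\nu>0$, all pairs $\mu_3^a,\mu_3^b$ are within total variation distance $1-\nu$.**

Then $\mu_j^a$ is within $(1-\nu)^{\lfloor j/3\rfloor}$ of a stationary distribution $\pi$, and $\pi(y)\le1/d$ for all $y$. An arc with tail $x$ carries flow $\pi(x)/d$.

Let $h(y)$ be a colour carrying the most flow into $y$. An arc into $y$ is *dominant* if it has colour $h(y)$. Let $\phi_y$ be the non-dominant flow into $y$, and put $\phi=\sum_y\phi_y$.

*Suppose $\phi=\Omega(1)$.* Two independent stationary arcs have the same head and different colours with probability at least $\sum_y\pi(y)\phi_y\ge\phi^2/n$. For any given tails, this probability is at most $1/d$. So for a large constant $j$ and any $a\ne b$, there are $\Omega(n^{2j-1})$ pairs of $j$-step walks from $a$ and $b$ with a common end and different last colours.

The tail and colour of an arc determine its head. Thus any other coincidence of vertices or colours, or any prescribed internal vertex or colour, leaves only $O(n^{2j-2})$ choices. We therefore have connectors of length $2j$. Use one to close an unreserved rainbow path of length $\ell-2j$.

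*Suppose $\phi=o(1)$.* Fix a constant $\rho$ that is small in terms of $\varepsilon$, and let $A_i=\{y:\pi(y)\ge\rho^i/n\}$. We have $|A_1|\ge d/2$. Comparing flows shows that at most $\rho nd$ arcs go from $A_i$ to the complement of $A_{i+1}$.

Choose $1\le i\le1+1/\rho$ with $|A_{i+1}\setminus A_i|\le\rho n$. Then at most $3\rho n^2$ arcs from $A_i$ either leave $A_i$ or are non-dominant. Delete from $A_i$ the vertices with more than $\sqrt\rho\,n$ such out-arcs, and the $o(n)$ vertices with $\phi_y>\pi(y)/2$. In the remaining set $A$, each vertex has at least $d-5\sqrt\rho\,n$ dominant out-arcs into $A$.

For distinct $a,b\in A$ and a large constant $j$, the walk from $a$ enters $b$ at step $j$ along a dominant arc with probability $\Omega(1/n)$. This gives connectors of length $j$ whose last colour is $h(b)$. Apply the reservoir argument, ignoring that last colour.

Find an unreserved rainbow path of length $\ell$ in the graph of dominant arcs on $A$, and orient its edges along dominant arcs. No two of its arcs share a head, so it consists of at most two directed paths from one source. It therefore contains two disjoint directed subpaths of total length $\ell-2j$, each preceded by an unused arc of the path.

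If these subpaths start at $b_1$ and $b_2$, then $h(b_1)$ and $h(b_2)$ are distinct, unreserved and unused. Two disjoint connectors complete a rainbow $C_\ell$.

**Case 2: some $\mu_3^a,\mu_3^b$ are at distance $1-o(1)$.**

The same then holds after one and after two steps. All atoms of these distributions are at most $1/d<2/n$. Hence $d=(1/2+o(1))n$, and for $1\le j\le3$ the distributions $\mu_j^a,\mu_j^b$ are asymptotically uniform on complementary sets $A_j,B_j$ of size $(1/2+o(1))n$.

For $j=1,2$, almost every vertex of $A_j$ has out-neighbourhood within $o(n)$ of $A_{j+1}$, and similarly for $B_j$. If $A_2$ met both $A_1$ and $B_1$ in $\Omega(n)$ vertices, then $A_3$ would be close to both $A_2$ and $B_2$, which is impossible. So $A_2$ is close to $A_1$ or to $B_1$.

The edges that are arcs in both directions form a properly coloured graph. By the last paragraph, it has a subgraph $H$ of minimum degree $(1/2-o(1))n$ of one of two kinds: $H$ has $(1/2+o(1))n$ vertices, or $H$ is bipartite with two sides of that size.

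Connectors of length two exist for all pairs in the first kind, and for all pairs on the same side in the second. Closing a path of length $\ell-2$ finishes the proof, unless $H$ is bipartite and $\ell$ is odd.

In that case, classify each vertex of $G$ by a side of $H$ to which it sends at least $n/5$ arcs. Since $G$ has minimum degree greater than $n/2$, some edge $uv$ lies within a class. Extend it to a rainbow path $u'uvv'$ with $u',v'$ on the same side of $H$.

Find an unreserved rainbow path of length $\ell-7$ in $H$ that starts on this side and avoids these four vertices and three colours. Two connectors complete a rainbow $C_\ell$. ∎

## 4. Proof of Theorem 3

From now on the colouring is proper and $d$ is large. By passing to a subgraph of maximum average degree, we may assume that $G$ has average degree $d$ and minimum degree at least $d/2$. Let $\pi(v)=d(v)/(2e(G))$, so that $\mathbb E_\pi[1/d(v)]=1/d$.

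Let $W$ be the disjoint union of the vertex set and the colour set. Let $X\subseteq W$ contain each element independently with probability $p$. An *event* is an increasing function $f:2^W\to\{0,1\}$. Write
$$\bar f(p)=\mathbb E_X f(X),\qquad f^{+e}(X)=f(X\cup e),\qquad f^{-e}(X)=f(X\setminus e).$$
With $\partial_zf=f^{+\{z\}}-f^{-\{z\}}$, the Margulis–Russo formula says that $\bar f'(p)=\sum_z\mathbb E_X\,\partial_zf$.

For a vertex $x$, put $M_x=\{\{y,c(xy)\}:y\in N(x)\}$. By properness, the pairs in $M_x$ are disjoint, and no pair belongs to two different sets $M_x$. Set
$$\sigma=30\sqrt{(\log d)/d},\qquad \xi=\sigma/\min(p,1-p).$$

**Lemma 5.** Suppose $\xi\le1$. On a probability space independent of $X$, let $f,g$ be random events, $x$ a random vertex, and $\mathcal G$ a σ-field that determines $g$. Assume that $\mathbb P(x=v\mid\mathcal G)\le4/d$ for all $v$. Given all this, choose $e$ uniformly from $M_x$. Put
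$$q=\mathbb E[1/d(x)\mid\mathcal G],\qquad m=(1+\xi)\,\mathbb E\big[(q+\sigma/d)\,\bar g'(p)\big].$$
Then
$$\mathbb E(f-f^{-e})\le p\,m+\xi\,\mathbb E|f-g|+d^{-8},$$
$$\mathbb E(f^{+e}-f)\le(1-p)\,m+\xi\,\mathbb E|f-g|+d^{-8}.$$

*Proof.* Replacing each event $f(X)$ by $1-f(W\setminus X)$ and $p$ by $1-p$ exchanges the two claims. We prove the second.

Let $L_x=|\{e'\in M_x:e'\subseteq X\}|/(p^2d(x))$. Then $\mathbb E(f^{+e}-f)=\mathbb E[f(L_x-1)]$, and the same holds for $g$. By Chernoff's inequality, $|L_x-1|\le\xi$ except with probability at most $2e^{-\sigma^2d/6}$. Always $|L_x-1|\le d$. Therefore
$$\mathbb E(f^{+e}-f)\le\mathbb E(g^{+e}-g)+\xi\,\mathbb E|f-g|+d^{-9}.$$

Now condition on $\mathcal G$, and let $\alpha_{yc}=\mathbb P(e=\{y,c\})$. The pair determines $x$, so $\alpha_{yc}\le8/d^2$. The marginals $\alpha_y$ and $\alpha_c$ are at most $q$. Inserting first the vertex and then the colour gives
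$$\mathbb E(g^{+e}-g)=(1-p)\Big(\sum_y\alpha_y\,\mathbb E\,\partial_yg+\sum_c\mathbb E[Y_c\,\partial_cg]\Big),\qquad Y_c=\frac1p\sum_{y\in X}\alpha_{yc}.$$

The variable $Y_c$ has mean at most $q$. Its summands are independent and lie in $[0,b]$, where $b=8/(pd^2)$. For $u=\xi q+\sigma/d$, Bernstein's inequality gives
$$\mathbb P(Y_c>q+u)\le e^{-u^2/(2b(q+u))}\le e^{-\xi u/(4b)}\le e^{-\sigma^2d/32}\le d^{-28}.$$
Since $Y_c\le\alpha_c/p$, these exceptions contribute at most $d^{-27}$ in total. The rest is at most $(1-p)(q+u)\bar g'(p)$, by the Margulis–Russo formula. ∎

Suppose there is no rainbow path of length $k$. Let $v_0,\dots,v_k$ be a stationary simple random walk. Let $F_i$ be the event that some rainbow path of length $i$ ends at $v_i$ and has all its colours, and all its other vertices, in $X$. Then $F_0=1$ and $F_k=0$.

Put $e_i^{\pm}=\{v_{i\pm1},c(v_iv_{i\pm1})\}$. A path to $v_i$ that avoids $e_i^+$ extends to $v_{i+1}$. Hence
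$$F_i\ \ge\ F_i^{-e_i^+}\ \le\ F_{i+1}^{+e_{i+1}^-}\ \ge\ F_{i+1}.\tag{1}$$
Define
$$\Lambda=\sum_{i=1}^{k-1}\Big(\mathbb E\big(F_i-F_i^{-e_i^+}\big)+\mathbb E\big(F_i^{+e_i^-}-F_i\big)\Big).$$
By (1), $\sum_i\mathbb E(F_i-F_{i+1})_+\le\Lambda$. Since $F_0-F_k=1$, it follows that $\Lambda\ge1$ and $\sum_i\mathbb E|F_i-F_{i+1}|\le2\Lambda$.

Apply Lemma 5 to each term of $\Lambda$, with $f=F_i$ and $x=v_i$. For the deletion term, condition on $v_{i-1}$ and take $g=F_{i-1}$. For the insertion term, condition on $v_{i+1}$ and take $g=F_{i+1}$.

Write $q(v)$ for the average of $1/d(x)$ over $x\in N(v)$. Each $F_j$ occurs as $g$ at most once with weight $p$ and at most once with weight $1-p$. Thus
$$(1-4\xi)\Lambda\le(1+\xi)\sum_{j=1}^{k-1}\mathbb E\big[(q(v_j)+\sigma/d)\,\bar F_j'(p)\big]+2kd^{-8}.$$

For $p\in[5\sigma,1-5\sigma]$, divide by $1+\xi$ and use $\Lambda\ge1$. The left side is then at least $1-5\xi$. Integrate over this interval, using $\int\bar F_j'\le1$ and $\mathbb E\,q(v_j)=1/d$. We get
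$$1-O(\sigma\log d)\le(1+\sigma)k/d+2kd^{-8}.$$
So $k\ge d-O(\sqrt d\log^{3/2}d)$.

For a $d$-regular digraph, use the directed walk from a uniform vertex. Define $M_x$ by out-arcs for deletions and by in-arcs for insertions. Both families have the disjointness properties used in Lemma 5, and $q=1/d$ throughout. The same proof applies. ∎

## 5. Proof of Theorem 4

We keep the setting of Section 4 and put
$$\Delta=d^{1/7},\qquad s=d^{0.66},\qquad p_0=d^{-0.35},\qquad \eta=d^{-1/150}.$$
For a rooted tree $R$, let $f_{R,v}$ be the event that some rainbow copy of $R$ rooted at $v$ has all its colours and non-root vertices in $X$. Define
$$\theta(f)=\int_0^1(1-\bar f(p))\,dp,\qquad \Theta(R)=\mathbb E_{v\sim\pi}\,\theta(f_{R,v}).$$
A one-vertex tree has $\Theta=0$, and a tree with no rainbow copy has $\Theta=1$.

The next lemma is the gluing step of the Erdős–Sós proof.

**Lemma 6.** If $R$ is formed by identifying the roots of $R_1$ and $R_2$, then $\Theta(R)\le\Theta(R_1)+\Theta(R_2)$.

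*Proof.* By the beta integral, $(|W|+1)!\,\theta(f)$ counts the pairs of words $(A,B)$ such that $AB$ is an ordering of $W$ and $f(A)=0$. Consider such a pair for $f_{R,v}$ that is not counted for $f_{R_1,v}$.

Write $A=A_1A_2$, where $A_1$ is the shortest prefix satisfying $f_{R_1,v}$. Then $f_{R_2,v}(A_2)=0$, so $(A_2,A_1B)$ is counted for $f_{R_2,v}$. This map is injective, because $A_1$ is the shortest prefix of $A_1B$ satisfying $f_{R_1,v}$. Now average over $v$. ∎

A *twig* is a rooted tree with at most $s$ edges whose root has degree one. Order its edges depth first, always visiting a largest child subtree last.

Its *greedy embedding* starts from a root image with law $\pi$. Each new vertex goes to a uniformly random neighbour of its parent's image, among those that keep the embedding injective and rainbow. At most $2s$ neighbours are excluded. So each step has law at most $1+5s/d$ times the uniform law on the neighbourhood.

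**Lemma 7.** In the greedy embedding, the image $x$ of each vertex satisfies $\mathbb E[1/d(x)]\le(1+O(d^{-0.01}))/d$.

*Proof.* Consider the step that embeds a child of $a$, and let $x$ be the image of $a$. Let $B\subseteq N(x)$ be the excluded set. Put $\beta_x(y)=\mathbb P(y\in B\mid x)$ and $Y=\sum_{y\in B}\beta_x(y)$. Then $\sum_y\beta_x(y)\le2s$ and $\mathbb EY=\mathbb E\sum_y\beta_x(y)^2$.

Keeping the functions $\beta_x$ fixed, compare the partial embedding with the stationary tree-indexed random walk, which excludes nothing. By reversibility, that walk can be generated outwards from $a$.

Given $x$, each step of this walk introduces a vertex and a colour, and each of these excludes at most one neighbour of $x$. The $\beta_x$-weight so excluded is at most $2$ and has conditional mean at most $8s/d$. Hence $\mathbb Ee^{Y/2}\le e^{8s^2/d}$ for the walk.

The greedy law is at most $e^{5s^2/d}$ times the law of the walk. Jensen's inequality therefore gives $\mathbb EY\le26s^2/d$ for the greedy embedding.

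Given only $x$, the child is mapped to $y$ with probability between $(1-\beta_x(y))/d(x)$ and $(1+5s/d)/d(x)$. Bound relative entropy by $\chi^2$-divergence. The mean relative entropy of this step from a uniform step is then at most
$$(2/d)\,\mathbb EY+25s^2/d^2=O(s^2/d^2).$$
By the chain rule and data processing, the law of every image has relative entropy $O(s^3/d^2)=O(d^{-0.02})$ from $\pi$. Pinsker's inequality and $1/d(x)\le2/d$ finish the proof. ∎

**Lemma 8.** Let $R$ have root $a_0$. Form $R'$ by adding a path $a_0\cdots a_m$ with $m\ge1$, attaching twigs at vertices of this path, and moving the root to $a_m$. If $R'$ has maximum degree at most $\Delta$ and $r=e(R')-e(R)$, then
$$\Theta(R')\le\Theta(R)+(1+3\eta)r/d+3p_0.$$

*Proof.* Take a stationary walk $v_0,\dots,v_m$. Given the walk, embed each twig at $a_i$ greedily from $v_i$, independently of the others.

Build $R'$ by attaching the twigs at $a_0$ one at a time, moving the root to $a_1$, attaching the twigs there, and so on. Each operation replaces the current rooted event $f$ by a new one $\tilde f$.

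For a root move, interpolate between $f$ and $\tilde f$ as in (1). For a twig with $u$ edges, let $E_j$ be the union of its first $j$ vertex–colour pairs, and use
$$f\ge f^{-E_1}\ge\dots\ge f^{-E_u}\ \le\ \tilde f^{+E_u}\ge\dots\ge\tilde f^{+E_1}\ge\tilde f.$$
The middle inequality holds because the twig can be added to any copy that avoids $E_u$.

This gives a chain of random events from $f_{R,v_0}$ to $f_{R',v_m}$. Put $\|h\|=\int_{p_0}^{1-p_0}\mathbb E|h|\,dp$. Let $\Lambda$ and $\Gamma$ be the sums of the norms of the decreasing and the increasing steps, respectively. Then
$$\Theta(R')-\Theta(R)\le\Lambda-\Gamma+2p_0.\tag{2}$$

Each decreasing step is a deletion $h-h^{-e}$ or an insertion $h^{+e}-h$. Here $e\in M_x$, where $x$ is the image of a tree vertex $a$, and we say that the step is *based at* $a$. Given $h$ and $x$, the law of $e$ is at most $1+5s/d$ times uniform. At the cost of this factor, replace $e$ by a fresh uniform pair and apply Lemma 5. We use the following σ-fields and comparison events, $g_a^-$ for deletions and $g_a^+$ for insertions.

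- If $a=a_i$, condition on $v_{i-1}$, or on $v_1$ when $i=0$. Let $g_a^-=g_a^+$ be one of the unmodified rooted events of the chain at that vertex.
- If $a$ is created by edge $j$ of a twig, condition on the root image and the first $j-1$ pairs. Let $g_a^-=f^{-E_{j-1}}$ and $g_a^+=\tilde f^{+E_{j-1}}$.

Write $q_a$ for the corresponding $q$. Integrate over $[p_0,1-p_0]$, where $\xi\le\sigma/p_0$, and sum over all decreasing steps.

*Comparison errors.* Bound $\|h-g_a^\pm\|$ by the sum of the norms of the intervening steps of the chain. Any given step is counted $O(\Delta)$ times for bases on the path.

For bases inside its twig, a step is counted once for each edge that is pending at that moment, meaning that its parent is embedded and its child is not. Largest subtrees are visited last, so there are $O(\Delta\log d)$ pending edges. The comparison errors therefore total at most
$$O\big(\sigma p_0^{-1}\Delta\log d\big)(\Lambda+\Gamma)=o(\eta)(\Lambda+\Gamma).$$

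*Main terms.* Each base has equally many deletions and insertions, apart from one unmatched step at each of $a_0$ and $a_m$. After adding two nonnegative terms, we have $r+1$ couples. Integration by parts gives
$$\int_0^1\Big(p\,(\bar g_a^-)'+(1-p)(\bar g_a^+)'\Big)dp\le1+\theta(g_a^-)-\theta(g_a^+).$$
Since $q_a+\sigma/d\le3/d$, a couple based at $a$ contributes at most
$$(1+o(\eta))\Big((1+2p_0)\,\mathbb E(q_a+\sigma/d)+\tfrac3d\,\|g_a^--g_a^+\|\Big).$$
By stationarity and Lemma 7, $\mathbb E(q_a+\sigma/d)\le(1+o(\eta))/d$. Each step of the chain lies between $g_a^-$ and $g_a^+$ for at most $s$ couples. So the last terms total $O(s/d)(\Lambda+\Gamma)$.

Altogether,
$$\Lambda\le(1+\eta)(r+1)/d+\eta(\Lambda+\Gamma).$$
Hence $(1-\eta)(\Lambda-\Gamma)\le(1+\eta)(r+1)/d$, and (2) completes the proof. ∎

*Proof of Theorem 4.* Let $T$ be the given tree. If $k<s$, embed it greedily. Otherwise, root $T$ at a leaf, and call a vertex *big* if it has at least $s$ descendants, counting itself.

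The big vertices form a subtree that contains the root and its child. At most $(k+1)/s$ big vertices have no big child. Cutting this subtree at its branching vertices splits it into at most $2(k+1)/s$ paths. The rest of $T$ consists of twigs, each of which we assign to one path containing its root.

Work from the leaves to the root. Apply Lemma 8 to each path with its twigs, and Lemma 6 at the branching vertices. This gives
$$\Theta(T)\le(1+3\eta)\frac kd+\frac{6p_0(k+1)}s\le\frac kd+3d^{-1/150}+6d^{-0.01}.$$
Since $d\ge k+k^{0.995}$, we have $k/d\le1-\frac12d^{-0.005}$. Thus $\Theta(T)<1$, and $G$ contains a rainbow copy of $T$. ∎

## References

1. N. Alon, A. Pokrovskiy, B. Sudakov, Random subgraphs of properly edge-coloured complete graphs and long rainbow cycles, *Israel J. Math.* 222 (2017).
2. C. Bowtell, R. Montgomery, A. Müyesser, A. Pokrovskiy, A proof of Andersen's rainbow path conjecture for large $n$, arXiv:2608.06369.
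3. M. Bucić, B. Frederickson, A. Müyesser, A. Pokrovskiy, L. Yepremyan, Towards Graham's rearrangement conjecture via rainbow paths, arXiv:2503.01825.
4. H. Chen, X. Li, Long heterochromatic paths in edge-colored graphs, *Electron. J. Combin.* 12 (2005).
5. H. Chen, X. Li, Color degree condition for long rainbow paths in edge-colored graphs, *Bull. Malays. Math. Sci. Soc.* 39 (2016).
6. N. Crawford, M. Sankar, C. Schildkraut, S. Spiro, Rainbow trees in hypercubes, arXiv:2508.14186.
7. A. Czygrinow, T. Molla, B. Nagle, R. Oursler, On odd rainbow cycles in edge-colored graphs, *European J. Combin.* 94 (2021).
8. B. Ergemlidze, E. Győri, A. Methuku, On the rainbow Turán number of paths, *Electron. J. Combin.* 26 (2019), P1.17.
9. A. Halfpap, The rainbow Turán number of $P_5$, *Australas. J. Combin.* 87 (2023), 403–422.
10. D. Johnston, P. Rombach, Lower bounds for rainbow Turán numbers of paths and other trees, *Australas. J. Combin.* 78 (2020).
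11. P. Keevash, D. Mubayi, B. Sudakov, J. Verstraëte, Rainbow Turán problems, *Combin. Probab. Comput.* 16 (2007), 109–126.
12. R. Montgomery, A. Pokrovskiy, B. Sudakov, Embedding rainbow trees with applications to graph labelling and decomposition, *J. Eur. Math. Soc.* 22 (2020).
13. L. Pósa, Hamiltonian circuits in random graphs, *Discrete Math.* 14 (1976).
14. O. Riordan, A. Scott, A short proof of the Erdős–Sós conjecture, arXiv:2609.15893.
15. C. Wilson, Rainbow paths in directed graphs, arXiv:2609.06706.
16. D. R. Wood, The Erdős–Sós theorem, arXiv:2609.17877.
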